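\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheoremstyle{mystyle}{}{}{\itshape}{}{\bfseries}{.}{ }{}
\theoremstyle{mystyle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\UZ}{\underline{\mathbb{Z}}}
\newcommand{\TV}{\mathsf{V}}
\newcommand{\MUR}{MU_{\mathbb{R}}}
\newcommand{\MUG}[1]{MU^{(\!(#1)\!)}}
\newcommand{\bX}{\overline{X}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tot}{Tot}
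\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}

\title[Norms and the Adams--Novikov spectral sequence]{Norms of Real Bordism and the Adams--Novikov Spectral Sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Adams--Novikov spectral sequence is the homotopy fixed point spectral sequence of a norm of Real bordism. Integrally, this holds for the norm to Thompson's group $\TV$, whose homotopy fixed point spectrum is the sphere spectrum. At the prime $2$ it holds in the limit for the spectra $N_2^{2^n}\MUR$, once the cyclic group is enlarged to an iterated wreath product. The classical Adams spectral sequence arises in the same way from $H\FF_p$. We also prove an algebraic detection theorem for the entire $E_2$-term, and show that every $2$-primary Adams--Novikov differential which ends below the top two diagonals is a slice differential for a finite $2$-group.
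\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The solution of the Kervaire invariant one problem by Hill, Hopkins and Ravenel \cite{HHR} rests on a comparison of two spectral sequences. Let $\MUR$ be the Real bordism spectrum, let $G$ be a group containing $C_2$, and write $\MUG{G}=N_{C_2}^G\MUR$. There is a map
\[
c:\Ext^{s,t}_{MU_*MU}(MU_*,MU_*)\longrightarrow H^s(G;\pi_t\MUG{G})
\]
from the Adams--Novikov spectral sequence to the homotopy fixed point spectral sequence. To rule out $\theta_j$ for $j\geq 7$, they take $G=C_8$ and localize the target. They prove that the candidates for $\theta_j$ have nonzero image, and then use the slice spectral sequence to show that this image cannot survive. Detection in the cohomology of a finite group goes back to Ravenel's work at odd primes \cite{Rav}.

Much effort has since gone into the target of $c$. For a cyclic $2$-group $G$, the slices of $\MUG{G}$ are built from $H\UZ$ and representation spheres. With this in mind Zeng \cite{Zeng} computed the $RO(G)$-graded coefficients of $H\UZ$ for $G=C_{p^2}$; see \cite{DuggerHazel,Zhang} for general cyclic groups. Behind such computations lies the question of how much the target of $c$ knows about the sphere. The literature contains a positive answer and a negative one.

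\begin{thm}[{\cite[Theorem~1.2]{LSWX}}]
The Hopf elements, the Kervaire classes and the $\bar\kappa$-family have nonzero image in $\pi_*\MUR^{C_2}$.
\end{thm}

\begin{thm}[{\cite[Theorem~1.1]{Hill}}]
For every $n$, the element $\eta^3$ maps to zero in the $C_{2^n}$-fixed points of $\MUG{C_{2^n}}$.
\end{thm}

Li, Shi, Wang and Xu \cite{LSWX} arrange these fixed point spectra in a tower under the sphere spectrum $\Sph$. By Hill's theorem its limit is not the sphere. Nor can $c$ be injective for any other finite group, because $|G|$ annihilates $H^1(G;-)$ while the groups $\Ext^{1,t}$ have unbounded exponent. Our first theorem gives a group for which $c$ is an isomorphism. Recall that Thompson's group $\TV$ is a finitely presented group which contains every finite group.

\begin{customthm}{\ref{thm-V}}
For any subgroup $C_2\subset\TV$, the unit map
\[
\Sph\longrightarrow(\MUG{\TV})^{h\TV}
\]
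is an equivalence, and $c$ is an isomorphism from the Adams--Novikov spectral sequence to the homotopy fixed point spectral sequence. Likewise $\Sph^{\wedge}_p\simeq(N_e^{\TV}H\FF_p)^{h\TV}$, and the homotopy fixed point spectral sequence of $N_e^{\TV}H\FF_p$ is the mod $p$ Adams spectral sequence.
\end{customthm}

In the $K(n)$-local category the analogous statement is the theorem of Devinatz and Hopkins \cite{DH}, with the Morava stabilizer group in the place of $\TV$. Globally, Rognes \cite{Rognes} describes $\Sph\to MU$ as a Hopf--Galois extension, with a coaction instead of a group action. The theorem says that a discrete group suffices for descent once enough copies of $MU$ are smashed together.

Our second theorem repairs the tower of \cite{LSWX} without changing its underlying spectra. Let $P_1=C_2$ and $P_{n+1}=P_n\wr C_2$. The $2$-group $P_n$ contains $C_{2^n}$, and the action of $C_{2^n}$ on $\MUG{C_{2^n}}$ extends to $P_n$.

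\begin{customthm}{\ref{thm-wreath}}
The unit map
\[
\Sph\longrightarrow\lim_n\,(\MUG{C_{2^n}})^{hP_n}
\]
is a $2$-adic equivalence. After tensoring with $\ZZ_2$, each page of the Adams--Novikov spectral sequence is the inverse limit of the corresponding pages of the homotopy fixed point spectral sequences. In particular
\[
\Ext^{s,t}_{MU_*MU}(MU_*,MU_*)\otimes\ZZ_2\cong\lim_n\big(H^s(P_n;\pi_t\MUG{C_{2^n}})\otimes\ZZ_2\big).
\]
\end{customthm}

Next we ask what a single finite group sees. The algebraic detection theorem of \cite[Theorem~11.2]{HHR} concerns the Kervaire classes on the $2$-line. The following one covers all classes in a range, and the rank it requires is logarithmic in the degree. We state here the case of Real bordism.

\begin{customthm}{\ref{thm-algdet}}
If a finite group $G\supset C_2$ has a subgroup isomorphic to $(\ZZ/2^r)^r$, then $c$ is $2$-locally injective on $\Ext^{s,t}$ for all $s$ and all $t<2^r$.
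\end{customthm}

For groups of larger rank, $c$ is injective on every page (Theorem \ref{thm-pages}). Consequently a class in the Adams--Novikov $E_2$-term supports a differential if and only if its image does for a suitable finite $2$-group. Away from the top two diagonals this differential occurs in the slice spectral sequence (Corollary \ref{cor-slice}). In this sense the comparison method of \cite{HHR} loses no information. We should stress that we compute no new differentials, and that the finite group depends on the bidegree.

All of these results come from one observation. A homology class of degree $t>0$ in a smash power of $MU$ involves at most $t/2$ of the factors. Therefore the positive degree homology of a norm is induced from small subgroups. Such modules have no cohomology over $\TV$. Over finite groups their cohomology consists of transfers, which die in a suitable tower and are annihilated by Euler classes.

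Several ingredients are borrowed. The properties of $\TV$ are due to Brown \cite{Brown} and to Szymik and Wahl \cite{SW}. Replacing a homotopy theoretic object by a discrete group with the same cohomology is the idea of Kan and Thurston \cite{KT}. Our transfer computation is the one behind the congruences for ghost components of Witt vectors, and inverting Euler classes is the method of Borel and Quillen \cite{Quillen}. Symmetric group actions on the homotopy of smash powers were studied by Whitehouse \cite{Whitehouse} and by Crossley and Whitehouse \cite{CW}. For relations between norms of $\MUR$ and of $H\FF_2$, see \cite{MSZ,Carrick}.

The paper is organized as follows. Section \ref{sec-comp} constructs $c$ as a map of filtered spectra, and Section \ref{sec-hom} describes the homology of a norm. In Section \ref{sec-V} we prove Theorem \ref{thm-V}, together with a version for genuine equivariant spheres. Section \ref{sec-tower} treats towers of finite groups. Finally, Section \ref{sec-det} contains the detection theorems and the comparison with slices.

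\section{The Comparison Map}\label{sec-comp}

\subsection{Norms}
We work in the $\infty$-category of spectra. Unless we say ``genuine'', a $G$-spectrum is a spectrum with an action of the discrete group $G$. The letter $R$ stands for $MU$ or $H\FF_p$, and $k=\pi_0R$. In both cases $R$ is a connective $E_\infty$-ring. The unit extends to a basis of $\pi_*(R\wedge R)$ over $\pi_*R$, and $H_*(R;k)$ is $k$-free of finite type with $H_0(R;k)=k$.

\begin{defi}
Let $C\subset G$ be a subgroup acting on the $E_\infty$-ring $R$. The \textbf{norm} $N_C^GR$ is the value on $R$ of the left adjoint of restriction from $E_\infty$-rings with $G$-action to $E_\infty$-rings with $C$-action. A \textbf{$G$-power} of $R$ is a nonempty coproduct $X$ of such norms. We write $\bX$ for the cofibre of the unit $\Sph\to X$.
\end{defi}

The underlying ring of $X$ is the coproduct $R^{\wedge\Omega}$, where $\Omega$ is the disjoint union of the sets $G/C$. If $\Omega$ is infinite, this is the colimit of the finite smash powers along unit maps. An element $g\in G$ carries the factor indexed by $\omega$ to the factor indexed by $g\omega$. By the double coset formula, the restriction of a $G$-power to a subgroup is again a power.

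We write $\MUG{G}=N_{C_2}^GMU$, with $C_2$ acting by complex conjugation. For finite $G$ this is the spectrum with $G$-action that underlies the genuine norm of \cite{HHR}.

\subsection{The descent filtration}

\begin{defi}
For a spectrum $Y$, let
\[
\Fil^tY=\Tot\,\tau_{\geq t}(R^{\wedge(\bullet+1)}\wedge Y)
\]
and $\gr^tY=\Fil^tY/\Fil^{t+1}Y$. Let $C_t(Y)$ be the cochain complex with
\[
C_t^j(Y)=\pi_t(R^{\wedge(j+1)}\wedge Y).
\]
\end{defi}

We need four standard facts about this filtration.
\begin{enumerate}
\item We have $\gr^tY=\Tot\Sigma^tH(C_t^\bullet(Y))$, so $\pi_{t-s}\gr^tY=H^sC_t(Y)$. The spectral sequence of $\Fil^*Y$ is the $R$-based Adams spectral sequence from the $E_2$-page on \cite[Proposition~6.3]{Levine}. We denote its pages by $E_r^{s,t}(Y)$.
\item The filtration is \textbf{complete}, meaning that $\lim_t\Fil^tY=0$. This holds because limits commute.
\item If $Y$ is $b$-connective and $t\leq b$, then $\Fil^tY$ is the $R$-nilpotent completion of $Y$. This is $Y$ for $R=MU$ and $Y^\wedge_p$ for $R=H\FF_p$ \cite[Theorems~6.5 and~6.6]{Bousfield}.
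\item If $Y$ admits an $R$-module structure, then $\tau_{\geq t}Y\to\Fil^tY$ is an equivalence. Indeed $Y\to R^{\wedge(\bullet+1)}\wedge Y$ is split, and splittings are preserved by any functor.
\end{enumerate}

If $Y$ is a $G$-spectrum, we let $G$ act trivially on the factors $R^{\wedge(\bullet+1)}$. Then $(\Fil^*Y)^{hG}$ is a complete filtered spectrum, and
\[
\pi_{t-s}(\gr^tY)^{hG}=\HH^s(G;C_t(Y))
\]
is the hypercohomology of a complex of $G$-modules.

Now let $X$ be a $G$-power of $R$ and let $Y$ have trivial action. The underlying spectrum of $X\wedge Y$ is an $R$-module, so (4) applies to it.

\begin{defi}
The \textbf{comparison map} is the map of filtered spectra
\[
c:\Fil^*Y\longrightarrow(\Fil^*Y)^{hG}\longrightarrow(\Fil^*(X\wedge Y))^{hG}\simeq(\tau_{\geq *}(X\wedge Y))^{hG}.
\]
\end{defi}

The target of $c$ gives the homotopy fixed point spectral sequence of $X\wedge Y$. For $Y=\Sph$ we denote its pages by $E_r^{s,t}(G,X)$, so that $E_2^{s,t}(G,X)=H^s(G;\pi_tX)$. The map $c$ is compatible with restriction to subgroups and with equivariant ring maps in $X$. It is a filtered version of the construction in \cite[Section~11.3]{HHR}.

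\begin{lem}\label{lem-ses}
There is an exact sequence of complexes of $G$-modules
\[
0\to C_t(Y)\to C_t(X\wedge Y)\to C_t(\bX\wedge Y)\to 0,
\]
and a cofibre sequence of $G$-spectra
\[
\Fil^tY\to\Fil^t(X\wedge Y)\to\Fil^t(\bX\wedge Y).
\]
\end{lem}

\begin{proof}
Forget the action. The multiplication $R\wedge R^{\wedge\Omega}\to R$ is an $R$-module retraction of $R\to R\wedge X$. So in each cosimplicial degree the cofibre sequence $Y\to X\wedge Y\to\bX\wedge Y$ becomes split. It therefore stays exact after applying $\pi_t$ or $\tau_{\geq t}$.
\end{proof}

\section{The Homology of a Norm}\label{sec-hom}

By Lemma \ref{lem-ses}, the obstruction to $c$ being an equivalence involves the $G$-modules $C_t^j(\bX\wedge Y)$. These have the form $\pi_t(B\wedge\bX)$ for an $R$-module $B$ with trivial action. We first reduce them to ordinary homology.

\begin{lem}\label{lem-filt}
Let $B$ be a bounded below $R$-module with trivial action. Then $\pi_t(B\wedge\bX)$ has a finite filtration by $G$-submodules, natural in $X$, with quotients
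\[
\pi_aB\otimes_kH_{t-a}(\bX;k),\qquad a<t.
\]
\end{lem}

\begin{proof}
Non-equivariantly, $R\wedge\bX$ is a wedge of positive suspensions of $R$. The map $\tau_{\geq a+1}B\to\tau_{\geq a}B$ is a map of $R$-modules. Its smash product with $\bX$ is thus a wedge of suspensions of itself, and so is injective on homotopy groups. Hence the groups $\pi_t(\tau_{\geq a}B\wedge\bX)$ form a finite filtration with quotients $H_{t-a}(\bX;\pi_aB)$. Since $H_*(\bX;k)$ is $k$-free and $\pi_aB$ is a $k$-module, these are the stated groups.
\end{proof}

Write $H_*(R;k)=k\oplus\overline{M}$, where $\overline{M}$ is the part of positive degree. For a subset $A\subset\Omega$, let $G_A$ be its setwise stabilizer.

\begin{lem}\label{lem-induced}
There is an isomorphism of $G$-modules
\[
H_t(\bX;k)\cong\bigoplus_A\Ind_{G_A}^G\big(\overline{M}^{\otimes A}\big)_t.
\]
Here $A$ runs over orbit representatives of the nonempty subsets of $\Omega$ with $|A|\leq t$, or with $|A|\leq t/2$ if $R=MU$. If $X=N_C^GR$ with $C$ finite, then $|G_A|\leq|A|\,|C|$.
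\end{lem}

\begin{proof}
By the K\"unneth theorem, $H_*(X;k)$ is the sum of the groups $\overline{M}^{\otimes A}$ over all finite subsets $A\subset\Omega$. The empty set gives the image of the unit. Every automorphism of $R$ preserves $\overline{M}$, so $g$ carries the summand for $A$ to the summand for $gA$. The bounds on $|A|$ hold because $\overline{M}$ begins in degree at least $1$, and in degree $2$ for $MU$. Finally, $G_A$ acts freely on the preimage of $A\subset G/C$ in $G$, which has $|A|\,|C|$ elements.
\end{proof}

\begin{exam}\label{exam-eta}
For $X=\MUG{G}$, the Hurewicz map gives an exact sequence
\[
0\to\pi_2X\to\Ind_{C_2}^G\ZZ_-\to\ZZ/2\to 0,
\]
where $\ZZ_-$ is the sign module. If the middle term has no cohomology, then $H^s(G;\pi_2X)\cong H^{s-1}(G;\ZZ/2)$. If $G$ is also acyclic, we obtain a single $\ZZ/2$ in degree $s=1$. This is the class $\alpha_1$ which detects $\eta$.
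\end{exam}

\section{Thompson's Group}\label{sec-V}

\subsection{The main computation}
Example \ref{exam-eta} shows what to ask of the group. Recall that a group is \textbf{acyclic} if it has the integral homology of a point. It is \textbf{of type $FP_\infty$} if $\ZZ$ has a resolution by finitely generated projective modules over the group ring. In that case group cohomology commutes with filtered colimits, and hence with direct sums.

\begin{thm}[{\cite[Theorems~4.17 and~4.21]{Brown}, \cite{SW}}]\label{thm-BSW}
Thompson's group $\TV$ is of type $FP_\infty$, satisfies $H^*(\TV;\ZZ\TV)=0$, and is acyclic.
\end{thm}

These are the only properties of $\TV$ that we use, apart from the existence of an element of order $2$.

\begin{lem}\label{lem-vanish}
Let $G$ be of type $FP_\infty$ with $H^*(G;\ZZ G)=0$. If a $G$-module $M$ is a direct sum of modules induced from finite subgroups, then $H^*(G;M)=0$.
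\end{lem}

\begin{proof}
Since cohomology commutes with sums, it vanishes on free modules. Every abelian group $L$ has a free resolution of length one, so cohomology also vanishes on $\ZZ G\otimes L$.

It remains to treat $\Ind_H^GL$, where $H$ is finite and $L$ is an $H$-module. Induction and coinduction agree for finite groups, so there is an exact sequence of $H$-modules
\[
0\to L\to\Ind_e^HL\to L'\to 0.
\]
Induce it to $G$. The middle term becomes $\ZZ G\otimes L$, so
\[
H^0(G;\Ind_H^GL)=0\quad\text{and}\quad H^{i+1}(G;\Ind_H^GL)\cong H^i(G;\Ind_H^GL').
\]
The result follows by induction on $i$, for all $L$ at once.
\end{proof}

\begin{thm}\label{thm-general}
Let $G$ be an acyclic group of type $FP_\infty$ with $H^*(G;\ZZ G)=0$. Let $C\subset G$ be a finite subgroup acting on $R$, and let $X=N_C^GR$. Then for every spectrum $Y$, the map
\[
c:\Fil^*Y\to(\tau_{\geq *}(X\wedge Y))^{hG}
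\]
is an equivalence of filtered spectra.
\end{thm}

\begin{proof}
Since $G$ is acyclic, $\Sigma^\infty BG_+\to\Sph$ is an equivalence. Thus $Z\to Z^{hG}$ is an equivalence for every spectrum $Z$ with trivial action, and in particular for $Z=\Fil^tY$. By Lemma \ref{lem-ses}, it remains to prove that $(\Fil^t(\bX\wedge Y))^{hG}=0$.

By completeness it is enough to show that $\HH^*(G;C_t(\bX\wedge Y))=0$ for all $t$. There is a first quadrant spectral sequence
\[
H^i(G;C_t^j(\bX\wedge Y))\Longrightarrow\HH^{i+j}(G;C_t(\bX\wedge Y)).
\]
So it suffices to show that $H^*(G;\pi_t(B\wedge\bX))=0$ for every $R$-module $B$ with trivial action.

Since $B$ is the filtered colimit of the modules $\tau_{\geq a}B$, we may assume that it is bounded below. By Lemmas \ref{lem-filt} and \ref{lem-induced}, the module $\pi_t(B\wedge\bX)$ then has a finite filtration whose quotients are sums of modules induced from the finite groups $G_A$. Lemma \ref{lem-vanish} completes the proof.
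\end{proof}

\begin{thm}\label{thm-V}
For any subgroup $C_2\subset\TV$, the unit map $\Sph\to(\MUG{\TV})^{h\TV}$ is an equivalence, and $c$ is an isomorphism from the Adams--Novikov spectral sequence to the homotopy fixed point spectral sequence. Likewise $\Sph^\wedge_p\simeq(N_e^{\TV}H\FF_p)^{h\TV}$, and the homotopy fixed point spectral sequence of $N_e^{\TV}H\FF_p$ is the mod $p$ Adams spectral sequence.
\end{thm}

\begin{proof}
By Theorem \ref{thm-BSW}, we may apply Theorem \ref{thm-general} with $Y=\Sph$. This identifies the spectral sequences. The statements about unit maps are the case of filtration $t=0$, by fact (3).
\end{proof}

\begin{cor}
Let $X=\MUG{\TV}$. The functor $Y\mapsto X\wedge Y$ from bounded below spectra to $X$-modules in $\TV$-spectra is fully faithful.
\end{cor}

\begin{proof}
The right adjoint is $(-)^{h\TV}$. The unit $Y\to(X\wedge Y)^{h\TV}$ is an equivalence by Theorem \ref{thm-general} and fact (3).
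\end{proof}

\begin{rmk}
By \cite{GIKR}, the $2$-complete $\mathbb{C}$-motivic stable stem $\pi_{n,w}$ is $\pi_n$ of the $2$-completion of $\Fil^{2w}\Sph$. It is therefore also $\pi_n$ of the $2$-completion of $(\tau_{\geq 2w}\MUG{\TV})^{h\TV}$.
\end{rmk}

\subsection{Genuine equivariant spheres}
The argument applies equally with the slice filtration in place of the Postnikov filtration. Let $\Gamma$ be a finite group. Write $\mathcal{P}_t$ for the regular slice $t$-connective cover of a genuine $\Gamma$-spectrum, and $\mathcal{P}^t_t$ for its $t$-slice \cite{Ullman}.

\begin{thm}\label{thm-genuine}
Let $T$ be a connective $E_\infty$-ring in genuine $\Gamma$-spectra, and let $\TV$ act on $X=T^{\wedge\TV}$ by permuting the factors. There is an equivalence of filtered genuine $\Gamma$-spectra
\[
\Tot\,\mathcal{P}_*(T^{\wedge(\bullet+1)})\simeq(\mathcal{P}_*X)^{h\TV}.
\]
\end{thm}

\begin{proof}
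As in fact (4), we have $\mathcal{P}_tX\simeq\Tot\mathcal{P}_t(T^{\wedge(\bullet+1)}\wedge X)$. This defines a map from left to right. Both filtrations are complete, so it suffices to show that
\[
\mathcal{P}^t_tB\to(\mathcal{P}^t_t(B\wedge X))^{h\TV}
\]
is an equivalence for $B=T^{\wedge(j+1)}$.

Let $\overline{T}$ be the cofibre of the unit of $T$. The multiplication splits the $T$-module $T\wedge T$ as $T\vee(T\wedge\overline{T})$. Taking smash powers over $T$ gives
\[
B\wedge X\simeq\bigvee_AB\wedge\overline{T}^{\wedge A},
\]
where $A$ runs over the finite subsets of $\TV$, and $\TV$ permutes the summands accordingly. Slices commute with wedges. So the cofibre $Z$ of $\mathcal{P}^t_tB\to\mathcal{P}^t_t(B\wedge X)$ is bounded above, and each group $\pi_i^HZ$ is a sum of $\TV$-modules induced from finite subgroups. By Lemma \ref{lem-vanish}, $Z^{h\TV}=0$. Finally $(\mathcal{P}^t_tB)^{h\TV}\simeq\mathcal{P}^t_tB$, because $\TV$ is acyclic.
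\end{proof}

\begin{rmk}
Take $\Gamma=C_{2^n}$ and let $T$ be the genuine norm $N_2^{2^n}\MUR$. The left hand side is then an equivariant Adams--Novikov filtration, which gives an $RO(\Gamma)$-graded spectral sequence of Mackey functors for the $T$-completed $\Gamma$-sphere. By \cite[Sections~5 and~6]{HHR}, the slices of $X$ are wedges of spectra $\Gamma_+\wedge_HS^{m\rho_H}\wedge H\UZ$. So this spectral sequence is built from the cohomology of $\TV$ with coefficients in sums of the Mackey functors computed in \cite{Zeng,Zhang}.
\end{rmk}

\section{Towers of Finite Groups}\label{sec-tower}

Over a finite group, induced modules do have cohomology. We now show that it disappears in a suitable inverse limit.

\subsection{Towers and transfers}
If $X$ is a $G$-power of $R$, then $X^{\wedge p}$ is a power of $R$ for the wreath product $G\wr C_p=G^p\rtimes C_p$. We regard $G\times C_p$ as a subgroup of the wreath product through the diagonal of $G^p$.

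\begin{defi}
A \textbf{$p$-tower} is a sequence of finite groups $G_n$ and $G_n$-powers $X_n$ of $R$, for $n\geq 1$, such that $X_1$ has finitely many factors and
\[
X_{n+1}=X_n^{\wedge p},\qquad G_n\times C_p\subset G_{n+1}\subset G_n\wr C_p.
\]
We write $G_\infty$ for the union of the groups $G_n$. A \textbf{wreath tower} is a $p$-tower in which $G_{n+1}=G_n\wr C_p$ for all $n$.
\end{defi}

Restriction to $G_n$, followed by the multiplication $X_n^{\wedge p}\to X_n$, defines a map $X_{n+1}^{hG_{n+1}}\to X_n^{hG_n}$. The same recipe applies to every object of Section \ref{sec-comp}, and it is compatible with $c$. All inverse limits below are taken along these maps.

Let $K=(C_p)^m$. By induction on $m$, we have
\begin{equation}\label{eq-iterate}
G_n\times K\subset G_{n+m}\qquad\text{and}\qquad X_{n+m}=X_n^{\wedge K}.
\end{equation}
The iterated multiplication $X_n^{\wedge K}\to X_n$ is the fold map of a coproduct of $E_\infty$-rings. It is therefore $G_n\times K$-equivariant, with $K$ acting trivially on the target. This commuting subgroup $K$ is what the chain of cyclic groups $C_{2^n}$ lacks.

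\begin{lem}\label{lem-transfer}
Let $H$ be a finite group and $K$ a finite $p$-group. Let $N=\FF_p\oplus\overline{N}$ be a graded $\FF_p[H]$-module, with the trivial module $\FF_p$ in degree $0$ and $\overline{N}$ in positive degrees. Let $W$ be an $\FF_p$-vector space, let $0<t<|K|$, and put $M=W\otimes(N^{\otimes K})_t$.

Suppose that $f:M\to M'$ is a map of $\FF_p[H\times K]$-modules and that $K$ acts trivially on $M'$. Then the composite
\[
H^i(H\times K;M)\xrightarrow{\ f_*\ }H^i(H\times K;M')\xrightarrow{\ \Res\ }H^i(H;M')
\]
is zero for every $i$.
\end{lem}

\begin{proof}
The module $M$ is the sum of the groups $W\otimes(\overline{N}^{\otimes A})_t$ over the subsets $A\subset K$ with $0<|A|\leq t$. Such a subset is nonempty and proper, so its stabilizer $L$ in $K$ is a proper subgroup. Thus $M$ is a finite sum of modules induced from subgroups $H\times L$ with $L\neq K$.

By Shapiro's lemma, every class in $H^i(H\times K;M)$ is a sum of transfers from these subgroups. The same is then true of its image under $f_*$. Now $K$ centralizes $H$ and acts trivially on $M'$. So for $y\in H^i(H\times L;M')$, the double coset formula reads
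\[
\Res^{H\times K}_H\Tr_{H\times L}^{H\times K}(y)=[K:L]\,\Res^{H\times L}_H(y)=0.\qedhere
\]
\end{proof}

\subsection{The limit}

\begin{thm}\label{thm-tower}
For every $p$-tower and every bounded below spectrum $Y$, the map
\[
(\Fil^tY)^{hG_\infty}=\lim_n\,(\Fil^tY)^{hG_n}\longrightarrow\lim_n\,(\tau_{\geq t}(X_n\wedge Y))^{hG_n}
\]
is a $p$-adic equivalence for all $t$.
\end{thm}

\begin{proof}
Call a tower of spectra $\{Z_n\}$ \emph{negligible} if $\lim_nZ_n/p=0$. Negligible towers are closed under shifts, extensions and limits. By Lemma \ref{lem-ses}, we must show that $\{(\Fil^t(\bX_n\wedge Y))^{hG_n}\}$ is negligible.

First let $W$ be an $\FF_p$-vector space and let $b>0$. If $p^m>b$, then the map
\[
H^i\big(G_{n+m};W\otimes H_b(\bX_{n+m};\FF_p)\big)\to H^i\big(G_n;W\otimes H_b(\bX_n;\FF_p)\big)
\]
is zero. Indeed, by \eqref{eq-iterate} it factors through the composite of Lemma \ref{lem-transfer}, with $H=G_n$ and $N=H_*(X_n;\FF_p)$. Hence the tower
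\[
\big\{H\big(W\otimes H_b(\bX_n;\FF_p)\big)^{hG_n}\big\}
\]
has pro-zero homotopy groups, and its limit is zero.

Next let $L$ be any $k$-module. The module $H_b(\bX_n;k)$ is $k$-free. So the mod $p$ reduction of the spectrum $H(L\otimes_kH_b(\bX_n;k))$ has homotopy groups $W\otimes H_b(\bX_n;\FF_p)$, where $W=L/p$ in degree $0$ and $W$ is the kernel of $p:L\to L$ in degree $1$. Thus the tower
\[
\big\{H\big(L\otimes_kH_b(\bX_n;k)\big)^{hG_n}\big\}
\]
is negligible.

By Lemma \ref{lem-filt}, the tower $\{H(C_t^j(\bX_n\wedge Y))^{hG_n}\}$ is a finite extension of these, so it is negligible. Totalizing over $j$ shows that $\{(\gr^t(\bX_n\wedge Y))^{hG_n}\}$ is negligible. Finally, by completeness, $\Fil^t$ is a limit of finite extensions of graded pieces.
\end{proof}

\begin{lem}\label{lem-acyclic}
For a wreath tower, $H_i(G_\infty;\FF_p)=0$ for all $i>0$.
\end{lem}

\begin{proof}
Let $K=(C_p)^m$ with $p^m>i$, and let $N=H^*(G_n;\FF_p)$. The group $G_{n+m}$ contains $G_n^K\rtimes K$, with $G_n$ as the diagonal of $G_n^K$. So restriction factors as
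\[
H^i(G_{n+m};\FF_p)\to H^0\big(K;(N^{\otimes K})_i\big)\to H^i(G_n;\FF_p),
\]
where the second map is the cup product. The cup product is $K$-invariant, so the second map is zero by Lemma \ref{lem-transfer} with $H=e$. Dually, the map $H_i(G_n;\FF_p)\to H_i(G_{n+m};\FF_p)$ is zero.
\end{proof}

\begin{prop}\label{prop-pages}
For every $p$-tower and every $r\geq 2$, the map
\[
c:E_r^{s,t}(\Sph)\otimes\ZZ_p\longrightarrow\lim_n\big(E_r^{s,t}(G_n,X_n)\otimes\ZZ_p\big)
\]
is split injective. For a wreath tower it is an isomorphism, and $\Sph\to\lim_nX_n^{hG_n}$ is a $p$-adic equivalence.
\end{prop}

\begin{proof}
Let $F^*$ be the $p$-completion of $\lim_n(\tau_{\geq *}X_n)^{hG_n}$. The groups $E_2^{s,t}(\Sph)$ and $E_2^{s,t}(G_n,X_n)$ are finitely generated, so $p$-completion tensors these spectral sequences with $\ZZ_p$. Inverse limits are exact on finitely generated $\ZZ_p$-modules, since these are compact. By induction on $r$, the $E_r$-page of $F^*$ is therefore the limit in the statement.

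Theorem \ref{thm-tower} identifies $F^*$ with the $p$-completion of $(\Fil^*\Sph)^{hG_\infty}$. Under this identification $c$ is induced by $BG_\infty\to *$. The base point of $BG_\infty$ provides a filtered retraction, which proves the first claim.

For a wreath tower, $\Sigma^\infty BG_\infty/p=0$ by Lemma \ref{lem-acyclic}. So $c$ is a filtered $p$-adic equivalence. The statement about the unit map is the case $t=0$.
\end{proof}

\begin{exam}
Let $R=MU$ and $p=2$. Consider the wreath tower with $G_1=C_2$ and $X_1=\MUR$, so that $G_n=P_n$. Let $\gamma_1$ generate $P_1$. Define $\gamma_{n+1}\in P_n\wr C_2$ to be the product of $(\gamma_n,1)$ with the generator of $C_2$. Then $\gamma_{n+1}^2=(\gamma_n,\gamma_n)$.

It follows that $\gamma_n$ generates a copy of $C_{2^n}$, and that these copies are nested. This cyclic group permutes the $2^{n-1}$ factors of $X_n$ transitively, and its subgroup of order $2$ acts on each factor by conjugation. So the restriction of $X_n$ to $C_{2^n}$ is $\MUG{C_{2^n}}$.
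\end{exam}

For this tower, Proposition \ref{prop-pages} is the theorem announced in the introduction.

\begin{thm}\label{thm-wreath}
The unit map $\Sph\to\lim_n(\MUG{C_{2^n}})^{hP_n}$ is a $2$-adic equivalence. For every $r\geq 2$, the Adams--Novikov spectral sequence satisfies
\[
E_r^{s,t}(\Sph)\otimes\ZZ_2\cong\lim_n\big(E_r^{s,t}(P_n,\MUG{C_{2^n}})\otimes\ZZ_2\big).
\]
\end{thm}

\begin{exam}
At any prime, take the wreath tower with $G_1=e$ and $X_1=R$. Then $G_{n+1}$ is a Sylow $p$-subgroup of $\Sigma_{p^n}$, acting on $R^{\wedge p^n}$ by permutations. The limit of the homotopy fixed point spectral sequences is the $p$-primary Adams--Novikov spectral sequence if $R=MU$, and the mod $p$ Adams spectral sequence if $R=H\FF_p$.
\end{exam}

\section{Detection by a Single Finite Group}\label{sec-det}

\subsection{The $E_2$-term}
We begin with a well-known bound on exponents, and include its proof. Let $v_p$ denote the $p$-adic valuation.

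\begin{lem}\label{lem-exp}
If $R=MU$ and $t>0$, then $p^{v_p(t)+1}$ annihilates $E_2^{s,t}(\Sph)_{(p)}$.
\end{lem}

\begin{proof}
We may assume that $t$ is even. The cosimplicial ring $\pi_*MU^{\wedge(\bullet+1)}_{(p)}$ represents the nerve of the groupoid of formal group laws and strict isomorphisms. For $q$ prime to $p$, the functor $F(x,y)\mapsto q^{-1}F(qx,qy)$ acts in degree $t$ by $q^{t/2}$. The strict isomorphisms $q^{-1}[q]_F(x)$ form a natural transformation from the identity to this functor. Hence $q^{t/2}-1$ annihilates the cohomology.

Take $q=3$ if $p=2$, and otherwise let $q$ be a generator of $(\ZZ/p^2)^\times$. Then $v_p(q^{t/2}-1)\leq v_p(t)+1$.
\end{proof}

\begin{thm}\label{thm-algdet}
Let $G$ be a finite group with a subgroup $K\cong(\ZZ/p^d)^r$. Let $X$ be either $N_e^GR$, or $\MUG{G}$ for some $C_2\subset G$. For all $s$ and all $t<p^r$, the kernel of
\[
c:E_2^{s,t}(\Sph)\longrightarrow H^s(G;\pi_tX)
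\]
is contained in $p^dE_2^{s,t}(\Sph)$. In particular, in this range $c$ is injective if $R=H\FF_p$ and $d=1$, and it is $p$-locally injective if $R=MU$ and $d=r$.
\end{thm}

\begin{proof}
It suffices to prove the first claim after restricting to $K$. A character $\chi:K\to\ZZ/p^d\subset\mathbb{Q}/\ZZ$ has an Euler class $y_\chi\in H^2(K;\ZZ)$. Let $\varepsilon$ be the product of the classes $y_\chi$ over all surjective $\chi$.

We claim that every element of $\HH^*(K;C_t(\bX))$ is annihilated by a power of $\varepsilon$. For $b\leq t$, Lemma \ref{lem-induced} shows that $H_b(\bX;k)$ is a sum of modules induced from subgroups $L\subset K$ of order at most $t$. Since $t<p^r$, such a subgroup is generated by fewer than $r$ elements. By Smith normal form, it lies in the kernel of some surjective $\chi$. So $\varepsilon$ restricts to zero on $L$, and it annihilates the cohomology of every module induced from $L$.

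By Lemma \ref{lem-filt}, a power of $\varepsilon$ annihilates $H^*(K;C_t^j(\bX))$. The same holds for the normalized cochains, which form a natural direct summand. These are the groups $\pi_t(R\wedge\overline{R}^{\wedge j}\wedge\bX)$, where $\overline{R}$ is the cofibre of the unit of $R$. They vanish for $j\geq t$ by connectivity. Thus the normalized complex is bounded, and the claim follows.

Now suppose that $c(x)=0$, and let $x'\in\HH^s(K;C_t(\Sph))$ be the inflation of $x$. By Lemma \ref{lem-ses}, $x'$ comes from $\HH^{s-1}(K;C_t(\bX))$. So $\varepsilon^Nx'=0$ for some $N$.

Let $M=E_2^{s,t}(\Sph)/p^d$. A complex of abelian groups is quasi-isomorphic to the sum of its shifted cohomology groups. So there is a map $C_t(\Sph)\to M[-s]$ in the derived category which induces the projection on $H^s$. It sends $x'$ to the residue class $\bar x\in M=H^0(K;M)$, and we obtain $\varepsilon^N\bar x=0$.

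Compute $H^*(K;M)$ with the tensor product of the periodic resolutions of the cyclic factors. All differentials vanish, since $p^dM=0$. Hence $H^*(K;M)$ contains the polynomial module $M[y_1,\dots,y_r]$, where the $y_i$ are the Euler classes of the coordinate characters. Each factor $y_\chi$ of $\varepsilon$ is a linear form in the $y_i$ with at least one coefficient prime to $p$. It therefore acts injectively on this module. We conclude that $\bar x=0$, which is the first claim.

The assertion for $H\FF_p$ is immediate. For $MU$ and $0<t<p^r$ we have $v_p(t)+1\leq r$, so Lemma \ref{lem-exp} applies. For $t=0$ the source of $c$ is $\ZZ$ in degree $s=0$, and $c$ is an isomorphism there.
\end{proof}

\subsection{Differentials}
From now on $R=MU$, and all groups are localized at $2$. The \textbf{$2$-rank} of a finite group is the largest rank of an elementary abelian $2$-subgroup.

\begin{thm}\label{thm-pages}
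For each bidegree $(s,t)$ there is an integer $N$ with the following property. If $G$ is a finite group of $2$-rank at least $N$ and $C_2\subset G$ is central, then
\[
c:E_r^{s,t}(\Sph)\longrightarrow E_r^{s,t}(G,\MUG{G})
\]
is injective for all $2\leq r\leq\infty$.
\end{thm}

\begin{proof}
In both spectral sequences, no differential enters filtration $s$ from the page $E_{s+1}$ on. So it suffices to treat the finitely many pages with $r\leq s+2$. The case $t=0$ is clear. For $t>0$ the source is finite, by Lemma \ref{lem-exp}.

Consider the $2$-tower with $G_n=(C_2)^n$ and $X_n=N_e^{G_n}MU$. By Proposition \ref{prop-pages}, the kernels of the maps $E_r^{s,t}(\Sph)\to E_r^{s,t}(G_n,X_n)$ form a decreasing sequence with trivial intersection. By finiteness, there is an $n$ for which the kernel vanishes for all $r\leq s+2$. Put $N=n+1$.

A group $G$ as in the statement has a subgroup $E\cong(C_2)^n$ with $E\cap C_2=e$. Since $C_2$ is central, $E$ acts freely on $G/C_2$. So the restriction of $\MUG{G}$ to $E$ is a coproduct of copies of $N_e^EMU$, and the fold map is an equivariant ring map from it to $N_e^EMU$. By naturality, the injective comparison map for $N_e^EMU$ factors through the one for $\MUG{G}$.
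\end{proof}

\begin{cor}\label{cor-diff}
Let $x\in\Ext^{s,t}_{MU_*MU}(MU_*,MU_*)$, and let $G$ be a finite group of sufficiently large $2$-rank with $C_2$ central. Then $x$ is a permanent cycle if and only if $c(x)$ is one. If $d_r(x)=y\neq 0$, then $d_r(c(x))=c(y)\neq 0$.
\end{cor}

\begin{proof}
The Adams--Novikov $E_2$-term vanishes where the filtration exceeds the stem. So only finitely many bidegrees can contain the target of a nonzero differential on $x$. Apply Theorem \ref{thm-pages} to each of them.
\end{proof}

\subsection{Slices}
For a genuine $G$-spectrum $Z$, the map $Z\to F(EG_+,Z)$ induces a map from the regular slice spectral sequence to the homotopy fixed point spectral sequence. The following comparison is a special case of results of Ullman \cite{Ullman}. We include the short argument.

\begin{prop}\label{prop-slice}
Let $Z$ be connective, and let $\mathcal{R}$ be the region $s<(t-s)-2$. The above map is an isomorphism on $E_2^{s,t}$ for $(s,t)\in\mathcal{R}$. It identifies the differentials whose targets lie in $\mathcal{R}$.
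\end{prop}

\begin{proof}
The fibre of $\mathcal{P}^t_tZ\to F(EG_+,\mathcal{P}^t_tZ)$ has $i$-th homotopy group
\[
[S^i\wedge\widetilde{EG},\mathcal{P}^t_tZ]^G.
\]
The spectrum $S^i\wedge\widetilde{EG}$ has contractible underlying spectrum, and its other geometric fixed points are $S^i$. For $i\geq 0$ it is therefore slice $2i$-connective, by the criterion of Hill and Yarnall \cite{HY}. So the displayed group vanishes when $2i>t\geq 0$. Taking $i=t-s$ and $i=t-s-1$ proves the first claim.

If a differential $d_r$ ends in $\mathcal{R}$, then its source lies in $\mathcal{R}$, and so do the targets of all shorter differentials on that source. By induction on $r$, the two spectral sequences have the same surviving cycles at the source and the same boundaries at the target. By naturality they then have the same $d_r$.
\end{proof}

Combining this with Corollary \ref{cor-diff}, we obtain our last result.

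\begin{cor}\label{cor-slice}
Let $d_r(x)=y$ be a nonzero differential in the $2$-local Adams--Novikov spectral sequence, with $y$ in the region $\mathcal{R}$. Let $G$ be a finite $2$-group of sufficiently large $2$-rank, with $C_2$ central. Then $d_r(c(x))=c(y)$ is a nonzero differential in the slice spectral sequence of $N_{C_2}^G\MUR$.
\end{cor}

The Adams--Novikov $E_2$-term is concentrated in the bidegrees where $t$ is even and $s\leq t-s$. So the only targets excluded from this corollary lie on the two diagonals $s=t-s$ and $s=t-s-2$.

\end{document}
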